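\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Question}{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\rarr}{\rightarrow}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}
\baselineskip=16pt

\title{The Pontryagin ring of real analytic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational Pontryagin ring of the normal bundle of a foliation of
codimension $q$ vanishes above degree $2q$ by Bott's theorem. The bound
is proven to be sharp for real analytic foliations in every
codimension. The proof compares two actions of $SL_2(\R)$ on the disk
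and uses no h-principle. Localization on bundles of teardrops gives
explicit examples on closed manifolds and lower bounds for the ranks of
the universal Pontryagin ring.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Pontryagin classes}
Let $\mathcal{F}$ be a smooth foliation of codimension $q$ on a manifold
$U$, and let $\nu$ be the normal bundle. The Pontryagin ring of
$\mathcal{F}$ is the subalgebra of $H^*(U)$ generated by
$$p_i(\nu)\in H^{4i}(U),\qquad 1\leq i\leq \lfloor q/2\rfloor\ .$$
Homology and cohomology are always taken with $\Q$-coefficients.
By Bott's theorem \cite{Bott}, the Pontryagin ring is zero in degrees
greater than $2q$.

For foliations with a classical transverse geometry, much more vanishes.
The Pontryagin ring of a Riemannian, conformal, or projective foliation
is zero in degrees greater than $q$, see \cite{NS,Pas}.

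Bott's bound is nevertheless attained by $C^\infty$ foliations.
Thurston \cite{Th2} proved that the classifying space of framed
$C^\infty$ Haefliger structures of codimension $q$ is
$(q+1)$-connected. Hence $p_1$ can be nonzero in codimension 2.
Products then settle all $q$, as observed by Morita \cite{Mor}. A survey
is given in \cite{Hur}. Flat surface bundles of nonzero signature
\cite{KM} are a second source of examples in codimension 2.

\subsection{Analytic foliations}
Both constructions rest on the perfectness of groups of $C^\infty$
diffeomorphisms. They give no formula for the holonomy, and they do not
apply to real analytic foliations, which already behave differently in
codimension 1 \cite{Hae1}. The closest analytic substitute is Tsuboi's
perfectness theorem for manifolds with suitable circle actions
\cite{Ts}. It does not cover surfaces of genus at least 2, while sphere
and torus bundles over surfaces have signature 0. To our knowledge, the
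sharpness of Bott's bound in the analytic category has been open, even
for $q=2$. The main result of the paper settles the question.

\begin{Theorem}\label{main}
For every $q$, there is a real analytic foliation of codimension $q$ for
which every monomial in the classes $p_i(\nu)$ of degree at most $2q$ is
nonzero in rational cohomology.
\end{Theorem}

Let $B\Gamma_q^\omega$ be the classifying space of real analytic
Haefliger structures of codimension $q$. Theorem \ref{main} will be
deduced from the following statement, proven in Section \ref{two}.

\begin{Proposition}\label{pone}
The class $p_1\in H^4(B\Gamma^\omega_2)$ is nonzero.
\end{Proposition}

\subsection{Ranks}
The nonvanishing of the monomials does not imply their linear
independence. Let $N(m,r)$ be the number of partitions of $m$ with at
most $r$ parts greater than 1.

\begin{Theorem}\label{rank}
For $2m\leq q$, the rank of
$$\nu^*: H^{4m}(BO(q)) \rarr H^{4m}(B\Gamma_q^\omega)$$
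is at least $N(m,q-2m)$. In particular, $\nu^*$ is injective in all
degrees up to $8q/5$.
\end{Theorem}

The same bounds follow for $C^\infty$ structures, where Thurston's
connectivity theorem gives injectivity through degree $q+2$.

\subsection{Closed manifolds}
The manifolds constructed for Theorem \ref{main} are open. We also give
closed examples by explicit formulas.

\begin{Theorem}\label{closed}
Bott's bound is attained on closed manifolds as follows.
\begin{enumerate}
\item[(i)] For each $k\geq 1$, there is a closed manifold with a real
analytic foliation of codimension $2k+1$ satisfying $p_1(\nu)^k\neq 0$.
\item[(ii)] There is a closed $9$-manifold with a $C^\infty$ foliation of
codimension $2$ satisfying $p_1(\nu)\neq 0$ and transversely modelled on
an action of $PSL_2(\R)$ on a closed $2$-orbifold.
\end{enumerate}
\end{Theorem}

We do not obtain closed analytic examples attaining the bound in even
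codimension, nor injectivity of $\nu^*$ all the way to degree $2q$.

\subsection{Methods}
The action of a surface group on the circle at infinity can be filled in
by the hyperbolic plane. After passing to a double cover, it can also be
filled in by the linear plane $\R^2$. We show that the two boundaries
are homologous as analytic structures, up to the covering degree. The
Euler numbers of the fillings do not match, and $p_1$ measures the
discrepancy.

Several of the ideas have classical sources. Foliations built from
$SL_2(\R)$ underlie Thurston's variation of the Godbillon--Vey class
\cite{Th1}. The scaling argument of Section \ref{weights} is a standard
device in the homology of discrete groups, see \cite{Dup}. The family of
flat circle bundles in Section \ref{odd} is the one used by Lusztig
\cite{Lus}. Lemma \ref{loc} is a case of the localization formula
\cite{AB}, and the triangularity in Section \ref{ind} is Thom's argument
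for Pontryagin numbers \cite[\S 16]{MS}.

\section{Haefliger structures}

\subsection{Classifying spaces}\label{facts}
Let $\Gamma_q^\omega$ be the \'etale groupoid of germs of real analytic
diffeomorphisms of $\R^q$. An analytic Haefliger structure of codimension
$q$ on a CW complex is a $\Gamma_q^\omega$-structure in the sense of
\cite{Hae2}. Such a structure has a normal bundle and a classifying map to
$B\Gamma_q^\omega$, well defined up to homotopy. We require three standard
constructions.

\begin{enumerate}
\item[(a)] Structures of codimensions $q$ and $q'$ on two spaces
determine a structure of codimension $q+q'$ on the product. The normal
bundle is the direct sum. A trivial factor raises the codimension without
changing the Pontryagin classes.

\item[(b)] Let a discrete group $D$ act analytically on a $q$-manifold
$X$. The Borel construction
$$X_D=ED\times_D X$$
carries an analytic structure with normal bundle $(TX)_D$. The structure
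is natural for analytic local diffeomorphisms $X\rarr X'$ which are
equivariant with respect to a homomorphism $D\rarr D'$.

\item[(c)] Every analytic structure on a finite polyhedron $K$ is
pulled back from an analytic foliation of codimension $q$ on a manifold.
\end{enumerate}

Statement (c) is Haefliger's graph construction \cite{Hae2}. First pull
the structure back to an open subset $O$ of Euclidean space which retracts
to $K$. The graph is glued from open subsets of $O\times \R^q$ by maps
which are locally of the form
$$(y,x)\mapsto (y,\gamma(x))$$
with $\gamma$ analytic. Hence the graph is an analytic manifold, and the
foliation by the level sets of $x$ is analytic.

\subsection{Framings}
Let $\sB$ be the classifying space of oriented analytic structures of
codimension 2, and let $e\in H^2(\sB)$ be the Euler class of the normal
bundle. The pull-back of $p_1$ to $\sB$ is $e^2$. Let
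$$\sF\rarr \sB$$
be the circle bundle of rays in the normal bundle. An oriented structure
together with a field of rays in the normal bundle has a classifying map
to $\sF$.

In particular, suppose $D$ acts analytically on an oriented surface $X$,
preserving the orientation and a field of tangent rays. We then obtain
$$X_D\rarr \sF\ .$$
Up to homotopy, these maps are compatible with equivariant analytic local
diffeomorphisms preserving the orientations and the ray fields.

The Gysin sequence of $\sF\rarr\sB$ contains
$$H_4(\sB)\stackrel{\cap e}{\longrightarrow} H_2(\sB)
\stackrel{\tau}{\longrightarrow} H_3(\sF)\ .$$
The transfer $\tau$ sends the class of a surface to the class of the
circle bundle over it.

\begin{Lemma}\label{crit}
If $\sigma\in H_2(\sB)$ satisfies $\tau(\sigma)=0$ and
$\lan e,\sigma\ran\neq 0$, then $e^2\neq 0$.
\end{Lemma}

\begin{proof}
By exactness, $\sigma=z\cap e$ for a class $z\in H_4(\sB)$. Then
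$\lan e^2,z\ran=\lan e,\sigma\ran$.
\end{proof}

\section{Codimension 2}\label{two}

\subsection{The cylinder}
Fix a torsion free cocompact discrete subgroup $\Pi\subset SL_2(\R)$. Let
$$\Sigma=\Pi\backslash\mathbb{H}$$
be the associated hyperbolic surface, with Euler characteristic
$\chi\neq 0$. The group $\Pi$ acts on $\RP^1=\partial\mathbb{H}$. The
Borel construction
$$M=(\RP^1)_\Pi$$
is homotopy equivalent over $\Sigma$ to the unit tangent bundle of
$\Sigma$. Fix a fundamental class $[M]\in H_3(M)$.

Let $A=T^*\RP^1$. The fiber of $A$ over a line $p\subset\R^2$ is
$$A_p=\mathrm{Hom}(\R^2/p,\,p)\ .$$
Every nonzero $v\in p$ determines an element $\det(v,\cdot)\,v\in A_p$.
These elements orient the fibers, so $A$ has a vertical field of tangent
rays. Fix also an orientation of the surface $A$.

Let $\Omega$ be the space of real analytic sections of $A$. The discrete
group
$$D=\Omega\rtimes\Pi$$
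acts analytically on $A$, with $\Omega$ acting by translation in the
fibers. The orientation and the ray field are preserved. The projection
$A\rarr \RP^1$ induces a homotopy equivalence of Borel constructions, so
we have a map
\begin{equation}\label{class}
(\RP^1)_D\simeq A_D\rarr \sF\ .
\end{equation}

\subsection{The hyperboloid}\label{hyp}
The group $\Pi$ acts by conjugation on the one-sheeted hyperboloid
$$\mathcal{H}=\{\,w\in\mathfrak{sl}_2(\R)\ |\ \det w=-1\,\}\ .$$
An element $w\in \mathcal{H}$ has eigenvalues $\pm1$. The
$+1$-eigenline defines an equivariant map
$$\mathcal{H}\rarr \RP^1\ .$$
The fiber over $p$ consists of the endomorphisms which preserve $p$, act
by $+1$ on $p$, and act by $-1$ on $\R^2/p$. The fiber is therefore an
affine line with translation space $A_p$.

The symmetric matrices in $\mathcal{H}$ form an analytic section. Taking
the section as the origin, we obtain an analytic isomorphism
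$$\mathcal{H}\cong A\ .$$
The action of $\Pi$ on $\mathcal{H}$ is affine on the fibers, with the
standard linear part. Hence the action is given by a homomorphism
$$\rho_1:\Pi\rarr D,\qquad \rho_1(g)=(c(g),g)$$
for a cocycle $c:\Pi\rarr\Omega$.

For every integer $s\geq 0$, define the homomorphism
$$\rho_s(g)=(s\cdot c(g),g)\ .$$
Then $\rho_0$ is the standard action on the cotangent bundle. Let
$$z_s\in H_3((\RP^1)_D)$$
be the image of $[M]$ under $\rho_s$, and let
$$m_s\in H_3(\sF)$$
be the image of $z_s$ under \eqref{class}.

\subsection{Weights}\label{weights}

\begin{Lemma}\label{equal}
We have $m_0=m_1$.
\end{Lemma}

\begin{proof}
For $s>0$, multiplication by $s$ on the fibers is an analytic
diffeomorphism of $A$ which intertwines the actions $\rho_1$ and $\rho_s$.
It preserves the orientation and the ray field, and covers the identity
of $\RP^1$. Hence
\begin{equation}\label{scale}
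m_s=m_1\quad\text{for } s>0\ .
\end{equation}

To reach $s=0$, we use the fibration
$$B\Omega\rarr (\RP^1)_D\rarr M\ .$$
Since $\Omega$ is a $\Q$-vector space, the Serre spectral sequence has
$$E^2_{a,b}=H_a(M;\Lambda^b_\Q\,\Omega)\ .$$
The automorphism $(\omega,g)\mapsto(2\omega,g)$ of $D$ induces a self-map
$\mu$ of the fibration over the identity of $M$. The action of $\mu$ on
$E^2_{a,b}$ is multiplication by $2^b$, and
$$\mu(z_s)=z_{2s}\ .$$

All the classes $z_s$ project to $[M]$. The kernel of
$$H_3((\RP^1)_D)\rarr H_3(M)$$
has a filtration with quotients $E^\infty_{3-b,b}$ for $b=1,2,3$. Hence
the operator
$$(\mu-2)(\mu-4)(\mu-8)=\mu^3-14\mu^2+56\mu-64$$
annihilates $z_1-z_0$. Explicitly,
$$z_8-14z_4+56z_2-64z_1+21z_0=0\ .$$
After pushing forward to $\sF$ and applying \eqref{scale}, we find
$21m_0=21m_1$.
\end{proof}

\subsection{Caps}
Suppose $\Pi$ acts analytically, preserving the orientation, on an
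oriented surface $X$ diffeomorphic to $\R^2$. Then $X_\Pi\simeq\Sigma$.
Let
$$\sigma_X\in H_2(\sB)$$
be the image of the fundamental class.

Let $C\subset X$ be an invariant open annulus with an invariant field of
tangent rays $\ell$. We assume $\ell$ is transverse to an embedded circle
which generates $\pi_1(C)$.

\begin{Lemma}\label{cap}
The space $C_\Pi$ is homotopy equivalent to a closed oriented
$3$-manifold. The image of the fundamental class under the map
$C_\Pi\rarr\sF$ determined by $\ell$ is $\pm\tau(\sigma_X)$.
\end{Lemma}

\begin{proof}
Let $S(TX)\simeq S^1$ be the space of tangent rays of $X$. A field
transverse to an embedded circle in the plane has winding number $\pm1$.
Hence the equivariant map
$$\ell:C\rarr S(TX)$$
is a homotopy equivalence, and so is $C_\Pi\rarr S(TX)_\Pi$. The latter
space is the pull-back of $\sF\rarr\sB$ to $X_\Pi\simeq \Sigma$. Its
fundamental class maps to $\tau(\sigma_X)$ by the naturality of the
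transfer.
\end{proof}

We apply Lemma \ref{cap} to two actions.

\vspace{6pt}
\noindent{\em The hyperbolic cap.}
Consider the 2-sphere of rays in $\mathfrak{sl}_2(\R)$. The rays with
$\det\geq0$ form two disjoint closed disks. The interior of each is
$SL_2(\R)$-equivariantly isomorphic to $\mathbb{H}$. The remaining rays
form an open annulus isomorphic to $\mathcal{H}$.

Let $X$ be the complement of one of the closed disks, and let
$C=\mathcal{H}$. The orientation and the ray field are taken from
$\mathcal{H}\cong A$. The ray field is transverse to the section of
symmetric matrices. We write $\sigma_H$ for $\sigma_X$. By Lemma
\ref{cap} and the definition of $m_1$,
$$\tau(\sigma_H)=\pm m_1\ .$$
The inclusion $\mathbb{H}\subset X$ induces a homotopy equivalence of
Borel constructions, and the normal bundle on
$\mathbb{H}_\Pi\simeq\Sigma$ is $T\Sigma$. Hence
$$\lan e,\sigma_H\ran=\pm\chi\ .$$

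\vspace{6pt}
\noindent{\em The linear cap.}
Let $X=\R^2$ with the linear action, and let $C=\R^2\setminus\{0\}$ with
the outward radial field. We write $\sigma_L$ for $\sigma_X$. The map
$$C\rarr A,\qquad v\mapsto \big(\,[v],\ \det(v,\cdot)\,v\,\big)$$
is an analytic local diffeomorphism which is equivariant for $\rho_0$. It
carries the radial field to the vertical field, and we use it to orient
$X$. The image is the positive half of $A$, which is covered twice.
The induced map $C_\Pi\rarr M$ thus has degree $\pm 2$. By Lemma \ref{cap},
$$\tau(\sigma_L)=\pm2m_0\ .$$
The circle bundle of rays in $(\R^2)_\Pi$ is a fiberwise double cover of
$M$. Its Euler number is half of the Euler number of $M$, so
$$\lan e,\sigma_L\ran=\pm\chi/2\ .$$

\subsection{Proof of Proposition \ref{pone}}
By Lemma \ref{equal}, one of the two classes
$$\sigma=2\sigma_H\pm\sigma_L$$
satisfies $\tau(\sigma)=0$. Whatever the signs are,
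$$\lan e,\sigma\ran=\pm2\chi\pm\chi/2\neq0\ .$$
By Lemma \ref{crit}, $e^2\neq0$ in $H^4(\sB)$. Since $e^2$ is pulled
back from $p_1\in H^4(B\Gamma_2^\omega)$, the latter class is nonzero.
\qed

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{pone}, there is a finite polyhedron $K$ of dimension
4 with an analytic structure of codimension 2 for which $x=p_1(\nu)$ is
nonzero. Let $k=\lfloor q/2\rfloor$. Give $K^k$ the product structure,
with a trivial factor added if $q$ is odd. The total Pontryagin class is
$$\prod_{i=1}^k(1+x_i),\qquad x_i^2=0\ ,$$
where $x_i$ is pulled back from the $i^{th}$ factor.

A monomial in the Pontryagin classes of degree $4m\leq 2q$ has $m\leq k$.
It evaluates to a positive multiple of
$$\sum_{i_1<\cdots<i_m}x_{i_1}\cdots x_{i_m}\ ,$$
which is nonzero by the K\"unneth formula. By construction (c) of Section
\ref{facts}, the structure on $K^k$ is pulled back from an analytic
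foliation. All the monomials are then nonzero for the foliation. \qed

\section{Teardrops}

\subsection{Localization}
The teardrop $\sT$ is the closed analytic orbifold obtained by gluing
$\com$ to $\com/\{\pm1\}$ via $z=w^{-2}$. The circle acts by
$$z\mapsto\lambda z,\qquad w\mapsto\lambda^{-1/2}w\ .$$
There are two fixed points: a nonsingular point of tangent weight 1, and
a point of order 2 and tangent weight $-\frac12$.

Consider a principal circle bundle with Euler class $\varepsilon$ over a
closed oriented manifold $B$. Let
$$\pi:N\rarr B$$
be the associated bundle with fiber $\sT$, and let $V$ be the vertical
tangent orbibundle.

\begin{Lemma}\label{loc}
For $k\geq1$, we have
$\pi_*\big(p_1(V)^k\big)=(1-4^{-k})\,\varepsilon^{2k-1}$.
\end{Lemma}

\begin{proof}
The generator of the circle action is a section of $V$. It vanishes
transversely, with index $+1$ in the orbifold charts, along the two fixed
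loci $S_0$ and $S_\infty$. Hence
$$e(V)=[S_0]+[S_\infty]\ .$$
The loci have degrees $1$ and $\frac12$ over $B$, and $e(V)$ restricts to
$\varepsilon$ and $-\varepsilon/2$ respectively. Therefore
$$\pi_*\big(e(V)^{2k}\big)=\varepsilon^{2k-1}
+\frac12\Big(-\frac{\varepsilon}{2}\Big)^{2k-1}\ .$$
Finally, $p_1(V)=e(V)^2$.
\end{proof}

\subsection{Removing the orbifold locus}\label{remove}
Suppose $\dim N=4k$. Let
$$Y\rarr N$$
be the bundle of rays in $V^{\oplus(2k+1)}$, with fiber $S^{4k+1}$. The
isotropy group of order 2 acts on the fiber by the antipodal map. Hence
$Y$ is a closed manifold. By the rational Gysin sequence,
$$H^{4k}(N)\rarr H^{4k}(Y)$$
is injective.

The projection is a submersion in the orbifold charts. A foliation of $N$
therefore pulls back to a foliation of $Y$ of the same codimension, and
the normal bundles correspond. Analyticity is preserved. To prove Theorem
\ref{closed}, it suffices to construct the foliations on teardrop bundles.

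\subsection{Proof of Theorem \ref{closed}(i)}\label{odd}
Let $n=2k-1$ and $T^n=\R^n/\Z^n$. The group $\Z^n$ acts analytically on
$\R^n\times T^n\times\sT$ by
$$a\cdot(x,\theta,z)=\big(x+a,\ \theta,\
e^{2\pi i\lan a,\theta\ran}\cdot z\big)\ .$$
The foliation by the level sets of $(\theta,z)$ descends to an analytic
foliation of the quotient $N$. The codimension is $n+2=2k+1$, and
\begin{equation}\label{nuv}
\nu\cong\R^n\oplus V\ .
\end{equation}

The quotient $N$ has dimension $4k$. It is the teardrop bundle associated
to the Poincar\'e circle bundle on $T^n\times T^n$, for which
$$\varepsilon=\pm\sum_{i=1}^n dx_i\wedge d\theta_i\ .$$
By Lemma \ref{loc},
$$\int_N p_1(\nu)^k=\pm(1-4^{-k})\,(2k-1)!\neq0\ .$$
Section \ref{remove} completes the proof. \qed

\subsection{Proof of Theorem \ref{closed}(ii)}
We join the two caps of Section \ref{two} along a circle. Write
$$G=PSL_2(\R)=SU(1,1)/\{\pm1\}\ .$$
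An element $g\in G$ acts on the open unit disk $\mathbb{D}$ and on
$\com/\{\pm1\}$ by
$$z\mapsto\frac{az+b}{\bar bz+\bar a},\qquad v\mapsto av+b\bar v,
\qquad |a|^2-|b|^2=1\ .$$
Let $g(\theta)$ denote the action on the angular coordinate of
$\partial\mathbb{D}$.

Near the boundary of $\mathbb{D}$, put $z=e^{-t+i\theta}$. Then $g$ takes
the form
$$(\theta,t)\mapsto\big(\Theta_g(\theta,t),\ t\,J_g(\theta,t)\big)\ ,$$
where $\Theta_g$ and $J_g>0$ are analytic across $t=0$. By conformality,
$$\Theta_g(\theta,0)=g(\theta),\qquad J_g(\theta,0)=g'(\theta)\ .$$
Near infinity in $\com/\{\pm1\}$, put $e^{i\theta}=v/\bar v$ and
$t=|v|^{-2}$. Since $g'(\theta)=|\bar be^{i\theta}+\bar a|^{-2}$, the
action there is
$$(\theta,t)\mapsto\big(g(\theta),\ t\,g'(\theta)\big)\ .$$

Form the closed orbifold
$$\sT'=\mathbb{D}\ \cup\ S^1\ \cup\ \com/\{\pm1\}$$
with coordinates $(\theta,y)$ near the circle $y=0$. Here $y>0$ on
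$\mathbb{D}$, $y<0$ on $\com/\{\pm1\}$, and
$$t=e^{-1/y^2}$$
on both sides. Let $\phi(y)$ equal $e^{-1/y^2}$ for $y>0$ and $0$ for
$y\leq0$. The two actions are given near the circle by the single formula
$$(\theta,y)\mapsto\left(\Theta_g(\theta,\phi(y)),\
\frac{y}{\sqrt{1-y^2\log J_g(\theta,\phi(y))}}\right)\ .$$
The formula is $C^\infty$ in $(g,\theta,y)$, so $G$ acts smoothly on
$\sT'$. With the action of the rotation subgroup $SO(2)\subset G$, the
orbifold $\sT'$ is isomorphic to the teardrop $\sT$.

View $\Pi$ as a subgroup of $G$. The orbifold
$$N=\Pi\backslash(\mathbb{D}\times\sT')\ \cong\
(\Pi\backslash G)\times_{SO(2)}\sT'$$
is the teardrop bundle associated to the unit tangent bundle of $\Sigma$.
The disks $\mathbb{D}\times\{\mathrm{pt}\}$ define a foliation of
codimension 2 with normal bundle $V$. By Lemma \ref{loc},
$$\int_Np_1(\nu)=\pm\frac34\,\chi\neq0\ .$$
The manifold $Y$ of Section \ref{remove} is an $S^5$-bundle over $N$ and
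has dimension 9. \qed

\section{Independence}\label{ind}

\subsection{Primitive classes}
Let $s_k\in H^{4k}(BO)$ be the $k^{th}$ power sum of the squares of the
formal roots. The classes $s_k$ are additive under direct sums, and
$s_1=p_1$. For a partition $\mathbf{b}=(b_1,\ldots,b_l)$ of $m$, let
$$s_{\mathbf{b}}=s_{b_1}\cdots s_{b_l}\ .$$
The classes $s_{\mathbf{b}}$ form a basis of $H^{4m}(BO)$. For $2m\leq q$,
the latter group is $H^{4m}(BO(q))$.

Let $q_1=2$, and let $q_k=2k+1$ for $k\geq2$.

\begin{Lemma}\label{prim}
For each $k\geq1$, there is a class
$\zeta_k\in H_{4k}(B\Gamma^\omega_{q_k})$ with
$\lan s_k,\zeta_k\ran\neq0$.
\end{Lemma}

\begin{proof}
The case $k=1$ is Proposition \ref{pone}. For the foliation of Section
\ref{odd}, the splitting \eqref{nuv} gives $s_k(\nu)=p_1(\nu)^k$, which is
nonzero in $H^{4k}(Y)$.
\end{proof}

\subsection{Proof of Theorem \ref{rank}}
Let $\mathbf{a}=(a_1,\ldots,a_r)$ be a partition of $m$ with at most
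$q-2m$ parts greater than 1. Then
$$q_{a_1}+\cdots+q_{a_r}\leq q\ .$$
After adding trivial factors, the product of the classes $\zeta_{a_j}$
defines
$$\zeta_{\mathbf{a}}\in H_{4m}(B\Gamma_q^\omega)\ .$$
By additivity,
$$\lan s_{\mathbf{b}},\zeta_{\mathbf{a}}\ran=
\sum_{f}\ \prod_{j=1}^r\Big\lan\prod_{i\in f^{-1}(j)}s_{b_i},\
\zeta_{a_j}\Big\ran\ ,$$
where $f$ runs over the maps $\{1,\ldots,l\}\rarr\{1,\ldots,r\}$. A term
can be nonzero only if the parts indexed by $f^{-1}(j)$ add up to $a_j$
for every $j$. Hence the pairing is zero unless $\mathbf{b}$ refines
$\mathbf{a}$. On the diagonal, Lemma \ref{prim} yields
$$\lan s_{\mathbf{a}},\zeta_{\mathbf{a}}\ran=
|\mathrm{Aut}(\mathbf{a})|\ \prod_{j=1}^r\lan s_{a_j},\zeta_{a_j}\ran
\neq0\ .$$
The square matrix of pairings indexed by the $N(m,q-2m)$ allowed
partitions is triangular for the refinement order, with nonzero diagonal.
The rank bound follows.

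A partition of $m$ has at most $m/2$ parts greater than 1. If
$4m\leq8q/5$, then $m/2\leq q-2m$, so every partition is allowed and
$\nu^*$ is injective. \qed

\subsection{Further directions}
The action on $\sT'$ is not analytic along the circle $y=0$. Lemma
\ref{equal} replaces that circle by a homology, at the cost of
compactness.

\begin{Question}
Is there a real analytic foliation of codimension $2$ on a closed
manifold with $p_1(\nu)\neq0$?
\end{Question}

The classes $\zeta_k$ for $k\geq2$ use one more transverse direction than
Bott's theorem demands. By the proof of Theorem \ref{rank}, a positive
answer to the following question would show that Bott's relations are the
only relations among the Pontryagin classes of analytic foliations.

\begin{Question}
Is $s_k$ nonzero in $H^{4k}(B\Gamma_{2k}^\omega)$ for every $k$?
\end{Question}

\begin{thebibliography}{99}

\bibitem{AB} M. Atiyah and R. Bott, {\em The moment map and equivariant
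cohomology}, Topology {\bf 23} (1984), 1--28.

\bibitem{Bott} R. Bott, {\em On a topological obstruction to
integrability}, Proc. Sympos. Pure Math. {\bf 16} (1970), 127--131.

\bibitem{Dup} J. Dupont, {\em Scissors congruences, group homology and
characteristic classes}, World Scientific, 2001.

\bibitem{Hae1} A. Haefliger, {\em Structures feuillet\'ees et cohomologie
\`a valeur dans un faisceau de groupo\"\i des}, Comment. Math. Helv.
{\bf 32} (1958), 248--329.

\bibitem{Hae2} A. Haefliger, {\em Homotopy and integrability}, in
Manifolds -- Amsterdam 1970, Lecture Notes in Math. {\bf 197}, Springer,
1971, 133--163.

\bibitem{Hur} S. Hurder, {\em Classifying foliations}, Contemp. Math.
{\bf 498} (2009), 1--65.

\bibitem{KM} D. Kotschick and S. Morita, {\em Signatures of foliated
surface bundles and the symplectomorphism groups of surfaces}, Topology
{\bf 44} (2005), 131--149.

\bibitem{Lus} G. Lusztig, {\em Novikov's higher signature and families of
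elliptic operators}, J. Differential Geom. {\bf 7} (1972), 229--256.

\bibitem{MS} J. Milnor and J. Stasheff, {\em Characteristic classes},
Princeton University Press, 1974.

\bibitem{Mor} S. Morita, {\em A remark on the continuous variation of
secondary characteristic classes for foliations}, J. Math. Soc. Japan
{\bf 29} (1977), 253--260.

\bibitem{NS} S. Nishikawa and H. Sato, {\em On characteristic classes of
Riemannian, conformal and projective foliations}, J. Math. Soc. Japan
{\bf 28} (1976), 223--241.

\bibitem{Pas} J. Pasternack, {\em Foliations and compact Lie group
actions}, Comment. Math. Helv. {\bf 46} (1971), 467--477.

\bibitem{Th1} W. Thurston, {\em Noncobordant foliations of $S^3$}, Bull.
Amer. Math. Soc. {\bf 78} (1972), 511--514.

\bibitem{Th2} W. Thurston, {\em Foliations and groups of
diffeomorphisms}, Bull. Amer. Math. Soc. {\bf 80} (1974), 304--307.

\bibitem{Ts} T. Tsuboi, {\em On the group of real analytic
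diffeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009),
601--651.

\end{thebibliography}

\end{document}
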